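\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,a4wide}
\newcommand{\QQQ}{\mathcal Q}
\newcommand{\MM}{\mathcal M}
\newcommand{\TT}{\mathcal T}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\begin{document}
\title{The topological Veech dichotomy in rank three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the topological Veech dichotomy does not force a flat surface to have a rank one orbit closure. On every completely algebraically periodic surface in the stratum $\QQQ(5,3)$, each direction is either completely periodic or minimal. This applies to all surfaces of the stratum that are stabilized by a pseudo-Anosov homeomorphism, and to a dense set of surfaces with dense orbits. One example comes from the billiard in the triangle with angles $50^\circ$, $60^\circ$, $70^\circ$. We also determine the completely periodic surfaces in all strata of quadratic differentials of dimension six.
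\end{abstract}
\maketitle

\section{Introduction}

\subsection{Periodicity and the Veech dichotomy}

Veech~\cite{Ve} proved that if the affine group of a translation surface is a lattice, then each directional flow is either completely periodic or uniquely ergodic. Two weaker properties have been studied since. A surface satisfies the \emph{topological Veech dichotomy} if each direction is either completely periodic or minimal. It is \emph{completely periodic}, in the sense of Calta~\cite{Ca}, if each direction that contains a cylinder is completely periodic. The first property implies the second.

The Sah--Arnoux--Fathi (SAF) invariant vanishes in every periodic direction. A surface $(X,\omega)$ is \emph{completely algebraically periodic} if this invariant vanishes in the direction of every nonzero absolute period of $\omega$; see~\cite{Ca,CS}. All these terms apply to a quadratic differential through its orientating double cover.

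Calta~\cite{Ca} and McMullen~\cite{Mc2} found completely periodic surfaces of genus two that are not Veech surfaces. The first non-Veech surfaces with the topological dichotomy were branched covers of Veech surfaces~\cite{HS,SW,CHM}. Lanneau and Nguyen~\cite{LN} found primitive ones among the Prym eigenforms of $\QQQ(8)$ and $\QQQ(-1,2,3)$.

Recall that the \emph{rank} of an orbit closure is half the dimension of the image of its tangent space in absolute cohomology. All the examples above have rank one, and Wright~\cite{Wr2} proved that rank one implies complete periodicity. The converse fails: \cite{Wr2} records an example of Lanneau in $\mathcal H^{\rm hyp}(4)$. However, to our knowledge, every surface previously known to satisfy the topological dichotomy has rank one. In the direction of rigidity, Gottlieb Fenves~\cite{Go} recently proved that completely parabolic surfaces are Veech.

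We show that the topological dichotomy is compatible with an orbit that is dense in a stratum of rank three.

\begin{MainThm}\label{thm:A}
For $(Y,q)\in\QQQ(5,3)$, the topological Veech dichotomy, complete periodicity and complete algebraic periodicity are equivalent. They hold whenever $(Y,q)$ is stabilized by a pseudo-Anosov homeomorphism.

A surface with these properties either is a Veech surface or has a dense $\GL^+(2,\R)$-orbit in $\QQQ(5,3)$. Those with a dense orbit form a dense subset of the stratum.
\end{MainThm}

\begin{MainThm}\label{thm:B}
The unfolding of the triangle with angles $50^\circ,60^\circ,70^\circ$ satisfies the topological Veech dichotomy, and its orbit closure has rank three. In particular, for each initial direction, the billiard trajectories that avoid the vertices are either all periodic or all dense in the triangle.
\end{MainThm}

Lanneau and Nguyen studied strata of dimension five. Our last result settles complete periodicity in dimension six.

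\begin{MainThm}\label{thm:C}
Let $(Y,q)$ be a quadratic differential, not a square, in a stratum of dimension six. It is completely periodic if and only if either its orbit closure has rank one, or it is completely algebraically periodic and lies in one of the components
$$
\QQQ(5,3),\quad \QQQ^{\rm irr}(9,-1),\quad \QQQ(3,-1^7),\quad \QQQ^{\rm hyp}(3,3,-1^2).
$$
\end{MainThm}

Surfaces in the last two components have double covers that lie in, or cover surfaces of, $\mathcal H^{\rm hyp}(4)$. They thus reflect Lanneau's example. We do not claim that the minimal directions in Theorems~\ref{thm:A} and~\ref{thm:B} are uniquely ergodic, and we do not classify completely periodic surfaces in higher dimension.

\subsection{Prym loci of rank three}

Given $(Y,q)$, let $(X,\omega)$ be its orientating double cover and $\tau$ the deck involution. Let $\Sigma\subset X$ be the preimage of the singularities. We put $H=H^1(X,\Q)^-$, where the minus sign denotes the part on which $\tau$ acts by $-1$. The dimension of the stratum is $\dim H$ plus the number of singularities of even order. So a stratum of dimension six has rank three exactly when all its singularities have odd order. These strata are listed in Table~\ref{tab}. By~\cite{La}, they are connected, except that $\QQQ(3,3,-1^2)$ and $\QQQ(9,-1)$ have two components each.

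\begin{table}[htb]
$$
\begin{array}{c|l}
\text{genus of }Y&\text{strata}\\ \hline
0&\QQQ(3,-1^7),\ \QQQ(1^2,-1^6)\\
1&\QQQ(5,-1^5),\ \QQQ(3,1,-1^4),\ \QQQ(1^3,-1^3)\\
2&\QQQ(7,-1^3),\ \QQQ(5,1,-1^2),\ \QQQ(3,3,-1^2),\ \QQQ(3,1^2,-1),\ \QQQ(1^4)\\
3&\QQQ(9,-1),\ \QQQ(7,1),\ \QQQ(5,3)
\end{array}
$$
\caption{The strata of dimension six and rank three.}\label{tab}
\end{table}

In these strata $\tau$ fixes $\Sigma$ pointwise. Hence $H^1(X,\Sigma;\Q)^-=H$, and $H\otimes\C$ gives period coordinates. The two lifts of a saddle connection $\gamma$ form a closed cycle $\hat\gamma$ whose period is twice the holonomy of $\gamma$.

\subsection{Statements of results}

The special feature of $\QQQ(5,3)$ is topological.

\begin{Theorem}\label{thm:one}
On a surface in $\QQQ(5,3)$, every direction has at most one minimal component.
\end{Theorem}

We deduce a criterion for periodicity, with no assumption on the periods.

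\begin{Theorem}\label{thm:per}
On a surface in $\QQQ(5,3)$, a direction that contains a saddle connection is completely periodic if and only if its SAF-invariant vanishes.
\end{Theorem}

The converse statements rest on a result that holds in every genus.

\begin{Theorem}\label{thm:conv}
Let $(X,\omega)$ be a completely periodic translation surface whose orbit closure $\MM$ has rank $r\geq2$. Assume that the image of the tangent space of $\MM$ in absolute cohomology is defined over $\Q$. Then $(X,\omega)$ is completely algebraically periodic, and $r\geq3$.
\end{Theorem}

\subsection{Outline of the paper}

\begin{enumerate}
\item Section~\ref{sec:saf} contains the linear algebra of the SAF-invariant. As in~\cite{Ar,Mc2,LN}, an ergodic minimal component whose periods span a plane over $\Q$ cannot have zero invariant.
\item Theorem~\ref{thm:one} is proved in Section~\ref{sec:one}. A dimension count, in the spirit of~\cite{MZ}, reduces it to a few gluings of two tori. The emptiness of $\QQQ(3,1)$ plays a key role. The case of two slit tori corresponds to an exceptional case in Gendron and Tahar's classification of residues~\cite{GT}; our proof does not use their result.
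\item When the periods span a space of dimension three, Boshernitzan's ergodicity theorem no longer applies. To replace it, we show in Section~\ref{sec:lim} that limits of surfaces in $\QQQ(5,3)$ without thin cylinders are connected. Theorem~\ref{thm:per} follows in Section~\ref{sec:per}.
\item In Section~\ref{sec:conv} we prove Theorem~\ref{thm:conv}, by showing that the returns of a dense orbit to an open set have Zariski dense monodromy.
\item Theorem~\ref{thm:C} is proved in Section~\ref{sec:six}, and Theorems~\ref{thm:A} and~\ref{thm:B} in Section~\ref{sec:ex}.
\end{enumerate}

\section{SAF-invariant and minimal components}\label{sec:saf}

\subsection{Rational envelopes}

We identify homology and cohomology by the intersection form $\langle\,,\rangle$. Let $V$ be a rational vector space and $\rho\in V\otimes\R$. Write $\rho=\sum t_ih_i$, with $h_i\in V$ and with $t_i\in\R$ linearly independent over $\Q$. The span $E(\rho)$ of the $h_i$ is the \emph{envelope} of $\rho$. It is the smallest rational subspace whose real span contains $\rho$.

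Suppose that $\rho$ is the class of the transverse measure of a directional foliation, or of its restriction to an invariant subsurface. Up to a universal nonzero factor, the SAF-invariant is $\sum_{i,j}\langle h_i,h_j\rangle\,t_i\wedge_\Q t_j$; see~\cite{Ar}. Thus \emph{it vanishes if and only if $E(\rho)$ is isotropic}.

Let $P$ be the plane spanned by $\mathrm{Re}\,\omega$ and $\mathrm{Im}\,\omega$, and let $\pi_P$ be the symplectic projection onto $P$. If a rational class $c$ has nonzero period, then $\pi_Pc$ is a nonzero element of $P$ that vanishes on $c$. Up to scale, it is therefore the transverse class of the direction of that period.

The following lemma is well known; compare~\cite{Mc2,CS}.

\begin{Lemma}\label{lm:cap}
If $P$ is an eigenspace of a rational self-adjoint operator $T$, then $(X,\omega)$ is completely algebraically periodic. This is the case if $(X,\omega)$ is stabilized by a pseudo-Anosov homeomorphism.
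\end{Lemma}

\begin{proof}
Let $t$ be the eigenvalue. For rational $c$, the class $\pi_Pc$ is defined over $\Q(t)$, and its Galois conjugates span $E(\pi_Pc)\otimes\C$. They are eigenvectors of $T$ for distinct eigenvalues, hence pairwise orthogonal.

For an affine pseudo-Anosov map $\phi$, take $T=\phi^*+(\phi^*)^{-1}$. The leading eigenvalue of $\phi^*$ is simple~\cite[Theorem 5.3]{Mc1}, so $P$ is an eigenspace of $T$.
\end{proof}

\subsection{Components of a direction}

For the rest of this section, $(Y,q)$ lies in a stratum of Table~\ref{tab} and has a horizontal saddle connection. We put $\rho=[\mathrm{Im}\,\omega]$.

Let $\Gamma\subset Y$ be the graph formed by the singularities and the horizontal saddle connections, and let $\nu\geq1$ be its number of edges. Each component $Z$ of $Y\setminus\Gamma$ is a cylinder or a minimal component. Let $\hat Z$ be its preimage in $X$. Put $\iota(Z)=1$ if $Z$ has trivial linear holonomy, and $\iota(Z)=0$ otherwise. The space $H(Z)=H^1_c(\hat Z,\Q)^-$ has dimension
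$$
d(Z)=-\chi(Z)+\iota(Z).
$$
For a cylinder, $d=\iota=1$. Restricting the transverse measure to $\hat Z$ gives a class $\rho_Z\in H(Z)\otimes\R$, and $\rho=\sum\rho_Z$.

\begin{Lemma}\label{lm:count}
The spaces $H(Z)$ embed in $H$ as independent, pairwise orthogonal subspaces. Their sum is the annihilator of the edges of $\Gamma$. Moreover,
$$
\sum_Z d(Z)\leq5\qquad\text{and}\qquad \nu=6-\sum_Z\bigl(d(Z)-\iota(Z)\bigr).
$$
\end{Lemma}

\begin{proof}
The exact sequence of compactly supported cohomology for the preimage of $\Gamma$ in $X\setminus\Sigma$ gives an exact sequence $0\to\bigoplus H(Z)\to H\to\Q^\nu$. The last map is nonzero, because edges have nonzero holonomy. Classes with disjoint supports are orthogonal. Finally, $Y$ minus its singularities has Euler characteristic $-6=\sum\chi(Z)-\nu$.
\end{proof}

Each end of $Z$ is either an isolated point of $\Gamma$ or a \emph{face}, that is, a cyclic sequence of \emph{sides} of edges separated by \emph{corners}. There are $2\nu$ sides in total. A corner of angle $m\pi$ sends $m-1$ infinite separatrices into $Z$.

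Let $Z$ be minimal, and collapse each of its ends to a marked point. We get a closed surface with a minimal measured foliation without saddle connections. An end with $k$ infinite separatrices becomes a $k$-pronged point. Such a foliation is the horizontal foliation of a quadratic differential with the same singularities~\cite[Chapter II]{HM}. The stratum of this differential has dimension $d(Z)$.

By~\cite{MS2}, the strata $\QQQ(\emptyset)$, $\QQQ(1,-1)$, $\QQQ(3,1)$ and $\QQQ(4)$ of non-squares are empty. Listing the remaining strata of dimension at most three, with marked points allowed, gives the following.

\begin{Lemma}\label{lm:types}
A minimal component with $d(Z)\leq3$ is of one of these types.
$$
\begin{array}{c|c|c|c}
\text{stratum}&d(Z)&\iota(Z)&\text{number of ends}\\ \hline
\mathcal H(0)&2&1&1\\
\QQQ(-1^4)&2&0&4\\
\mathcal H(0,0)&3&1&2\\
\QQQ(0,-1^4)\text{ or }\QQQ(2,-1,-1)&3&0&5\text{ or }3
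\end{array}
$$
In particular, each of its ends has at most four infinite separatrices.
\end{Lemma}

We call a component of type $\mathcal H(0)$ a \emph{slit torus}. Its end is a face, and the holonomies of its sides add up to zero. So the face cannot have a single corner of angle $3\pi$ with all the others equal to $\pi$. It therefore has two corners of angle $2\pi$, the \emph{tips}, and all its other corners have angle $\pi$. The tips divide the face into two \emph{banks} of equal length.

\subsection{Ergodicity and drift}

The next lemma is a form of the argument of Arnoux~\cite{Ar} and McMullen~\cite{Mc2}.

\begin{Lemma}\label{lm:drift}
Let $Z$ be a minimal component. Suppose that there are integer classes $u_1,u_2\in H$ and real numbers $a\neq0$ and $b$ such that $\langle u_2,\rho_Z\rangle=0$ and
$$
\rho(\sigma)=a\,u_1(\sigma)+b\,u_2(\sigma)\quad\text{for every closed curve }\sigma\subset\hat Z.
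$$
Then the area measure is not ergodic for the horizontal foliation of $Z$.
\end{Lemma}

\begin{proof}
Represent $u_2$ by a smooth anti-invariant closed form that vanishes near $\Sigma$. Its Birkhoff average along the horizontal flow is a function on $\hat Z$, invariant under the flow and under $\tau$. The integral of this function is $\pm\langle u_2,\rho_Z\rangle=0$. If the area is ergodic on $Z$, the function vanishes almost everywhere.

Take a vertical segment $I\subset\hat Z$ and a typical point $x_0\in I$, with successive returns $x_n\in I$. Close up the leaf from $x_0$ to $x_n$ along $I$ to get a curve $\sigma_n$. Return times are bounded, so $u_2(\sigma_n)=o(n)$. Also $x_0-x_n=a\,u_1(\sigma_n)+b\,u_2(\sigma_n)$ is bounded. Each value of $u_2(\sigma_n)$ thus allows only boundedly many values of $x_n$. So $x_1,\dots,x_N$ take $o(N)$ values, and the leaf is closed. This contradicts minimality.
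\end{proof}

\begin{Corollary}\label{cor:lag}
Suppose that the horizontal SAF-invariant vanishes and that there is exactly one minimal component. Then there is no horizontal cylinder, and $E(\rho)$ is a Lagrangian subspace of $H$.
\end{Corollary}

\begin{proof}
Let $Z$ be the minimal component. The SAF-invariant is additive over components and vanishes on cylinders, so $E(\rho_Z)$ is isotropic.

Suppose that $\dim E(\rho_Z)\leq2$. Since $H=H^1(X,\Sigma;\Q)^-$, the \emph{relative} periods of $\rho_Z$ span a space of dimension at most two over $\Q$. These periods include the lengths of a first return map to a transversal that ends on separatrices. Boshernitzan~\cite{Bo} proved that a minimal interval exchange whose lengths span such a space is uniquely ergodic. This contradicts Lemma~\ref{lm:drift}.

So $E(\rho_Z)$ has dimension three and is Lagrangian. By Lemma~\ref{lm:count}, a cylinder would give a class orthogonal to $E(\rho_Z)$ but not contained in it. Hence there is no cylinder, and $\rho=\rho_Z$.
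\end{proof}

\section{Minimal components in $\QQQ(5,3)$}\label{sec:one}

In this section $(Y,q)\in\QQQ(5,3)$. We denote its zeros by $z_5$ and $z_3$; their cone angles are $7\pi$ and $5\pi$.

We use one remark repeatedly. If two consecutive sides of a face belong to the same edge, then the corner between them is the whole cone angle of a zero. This is impossible for a corner of angle at most $2\pi$.

\begin{Lemma}\label{lm:four}
A slit torus in $Y$ has at least four sides.
\end{Lemma}

\begin{proof}
Suppose that a slit torus $Z$ has at most three sides. Any two of them are consecutive, so they belong to distinct edges. One bank consists of a single side.

Delete $Z$, and glue to each other the two banks left in the complement. We obtain a closed flat surface of genus two. Each tip is removed, which lowers a cone angle by $2\pi$. A corner of angle $\pi$, if there is one, is replaced by a half-disc centered at a regular point of the opposite bank. This changes no cone angle.

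If at least one tip lies at $z_5$, the new surface belongs to $\QQQ(3,1)$, which is empty. So both tips lie at $z_3$. They are not adjacent around $z_3$, since no edge has both sides on $Z$. Hence $z_3$ has at least two further corners, and its angle is at least $6\pi$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
Suppose that the horizontal foliation has two minimal components $A$ and $B$, with $d(A)\leq d(B)$. By Lemmas~\ref{lm:count} and~\ref{lm:types}, we have $d(A)=2$ and $d(B)\leq3$, and any further component is a cylinder. Thus
$$
\nu=4-d(B)+\iota(A)+\iota(B).
$$
An isolated point of $\Gamma$ would be an end with five or seven separatrices. So both zeros lie on edges, and all ends are faces. By Lemmas~\ref{lm:types} and~\ref{lm:four}, a minimal component with $d=2$ has at least four sides, and one with $d=3$ has at least two. Comparing with the total of $2\nu$ sides gives $\iota(A)=\iota(B)=1$, and leaves two cases. In both there is no cylinder, and $A$ is a slit torus with exactly four sides.

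\medskip\noindent\textbf{Case (a): $d(B)=3$, $\nu=3$, and $B$ has two sides.}
The two faces of $B$ are loops $e$ and $f$, each with one corner of angle $3\pi$. They have the same length, because $B$ has trivial holonomy. They are distinct edges, since $Y\neq\overline B$. The third edge $g$ has both sides on $A$, and these sides are not consecutive. So the face of $A$ reads $e,g,f,g$.

The two corners of $A$ next to $e$ lie at the base point of $e$, and the other two lie at the base point of $f$. These base points must be the two zeros; say $e$ is based at $z_5$. Its angle $7\pi$ forces both tips of $A$ to be next to $e$. The banks of $A$ are then $e$ and $(g,f,g)$. This gives $|e|=|f|+2|g|$, which contradicts $|e|=|f|$.

\medskip\noindent\textbf{Case (b): $d(B)=2$, $\nu=4$, and $B$ is a slit torus with four sides.}
There are four tips and four corners of angle $\pi$. The zero $z_5$ needs at least four of these eight corners, so $z_3$ has at most four. We claim that $z_3$ has an even number of corners and an even number of tips. This is absurd, because its angle $5\pi$ is the number of its corners plus the number of its tips, times $\pi$.

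The number of edges with one side on $A$ and the other on $B$ is even and positive.

Suppose that there are two such edges, $e$ and $f$. The faces read $e,g,f,g$ and $e,h,f,h$. Then $e$ and $f$ are loops, based at different zeros, and each zero has two corners of $A$ and two of $B$. If $|e|=|f|$, each bank of $A$ contains one side of $g$ and one of the loops. So $A$ has one tip at each zero, and the same holds for $B$. If $|e|\neq|f|$, the longer loop is an entire bank of both tori, so all four tips lie at its base point. The claim holds in either case.

Suppose that there are four such edges. Corners of $A$ and $B$ alternate around each zero. So $z_3$ has an even number of corners, and this number is four, because two corners have total angle at most $4\pi$. Hence $z_5$ also has four corners.

Let $\sigma_A$ and $\sigma_B$ be the $4$-cycles that give the order of the edges along the two oriented faces. The corners of $A$ at a given zero correspond to a cycle of $\sigma_B\sigma_A$. So this product is a double transposition. Normalize $\sigma_A=(1234)$. If the product were $(12)(34)$ or $(14)(23)$, then $\sigma_B$ would be a transposition. The product is therefore $(13)(24)$, and each zero carries a pair of opposite corners of $A$. The same holds for $B$.

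If the tips are opposite in both tori, each torus has zero or two tips at $z_3$. Otherwise, one edge is an entire bank of one torus. Its length is the sum of the other three lengths, so it is an entire bank of the other torus as well. Then each torus has exactly one tip at $z_3$. This proves the claim.
\end{proof}

\section{Limits of surfaces in $\QQQ(5,3)$}\label{sec:lim}

Let $Y_k$ be a sequence of unit area surfaces in $\QQQ(5,3)$. We say that it has \emph{no thin cylinder} if, for every $h>0$, there is $\eps>0$ such that for large $k$ no cylinder of $Y_k$ has height at least $h$ and circumference at most $\eps$.

We recall the usual limit of such a sequence; see~\cite[\S\S4--5]{MS1} and~\cite{MW}. A very long Delaunay edge crosses a tall cylinder, so here the Delaunay edges are bounded. Pass to a subsequence along which the triangulations are combinatorially constant and the edge vectors converge. Call an edge \emph{short} if it tends to zero. Triangles with no short edge have nondegenerate limits. The others collapse to segments or points, and a closed chain of triangles collapsing to a segment would be a thin cylinder.

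Gluing the limit triangles gives a closed flat surface $Y_\infty$ with marked points. It has area one and may be disconnected. Each compact subset of $Y_\infty$ that avoids the marked points embeds in $Y_k$, by maps whose derivatives tend to $\pm\Id$. As these subsets exhaust $Y_\infty$, the complements of their images lie in arbitrarily small neighborhoods of the zeros of $Y_k$.

\begin{Proposition}\label{prop:conn}
If $(Y_k)$ has no thin cylinder, then $Y_\infty$ is connected.
\end{Proposition}

\begin{proof}
We construct a surface in $\QQQ(5,3)$ that has one horizontal minimal component for each component of $Y_\infty$. Rotate all the surfaces by the same angle, so that none of them, including $Y_\infty$, has a horizontal or vertical saddle connection.

We use the $L^\infty$-Delaunay triangulations of the $Y_k$; see~\cite{Gu}. Each triangle is inscribed in an immersed square that has horizontal and vertical sides and no zero in its interior, and the three vertices lie on three distinct sides of the square. Up to reflections in the axes, the vertices are therefore
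\begin{equation}\label{eq:tri}
(0,0),\ (a,b'),\ (a',b),\qquad 0<a'<a,\quad 0<b'<b,
\end{equation}
and the area is $(ab-a'b')/2$. The squares have bounded size, because the diameters of the $Y_k$ are bounded. Pass to a subsequence along which these triangulations, and the positions~\eqref{eq:tri} of their triangles, are combinatorially constant and the edge vectors converge. From now on, ``short'' refers to these triangulations.

An edge that is not short lies in an empty square of definite size. The limit square is immersed in $Y_\infty$, so the limit of the edge is a union of saddle connections of $Y_\infty$. In particular, it is neither horizontal nor vertical. It follows that the triangles with no short edge have nondegenerate limits. These limits tile $Y_\infty$, and they are adjacent through chains of triangles with exactly one short edge.

Fix $k$. Keep the horizontal coordinate of every edge of $Y_k$, and replace its vertical coordinate by the limiting value. In~\eqref{eq:tri} we still have $0<a'<a$ and $0\leq b'\leq b$. So a triangle keeps positive area unless $b=0$, which happens exactly when its three edges are short. In that case it flattens to a horizontal segment.

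The vertical foliation of $Y_k$ is minimal. So its leaves meet the union of the flattened triangles in segments of bounded length, and none of these segments joins two zeros. Collapse these segments. We obtain a flat surface $Y^\flat$ whose vertical foliation is topologically that of $Y_k$. Cone angles and linear holonomy can be read from this foliation, so $Y^\flat\in\QQQ(5,3)$.

On $Y^\flat$ the short edges are horizontal, so no horizontal leaf crosses them. The other edges have the same heights as on $Y_\infty$. Thus a horizontal leaf crosses the nondegenerate triangles exactly as the corresponding leaf of $Y_\infty$ does. The horizontal foliation is minimal on each component of $Y_\infty$, so each of them gives a different minimal component of $Y^\flat$. By Theorem~\ref{thm:one}, there is only one.
\end{proof}

\section{Algebraic periodicity implies the topological dichotomy}\label{sec:per}

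\begin{proof}[Proof of Theorem~\ref{thm:per}]
The SAF-invariant of a periodic direction vanishes. Conversely, let $Y\in\QQQ(5,3)$ have unit area, a horizontal saddle connection $\gamma$, and zero horizontal SAF-invariant. Suppose that $Y$ is not horizontally periodic. By Theorem~\ref{thm:one} and Corollary~\ref{cor:lag}, there is one minimal component $Z$, there is no horizontal cylinder, and $E(\rho)$ is Lagrangian.

Since $\rho(\hat\gamma)=0$, the class $\hat\gamma$ is orthogonal to $E(\rho)$, so it belongs to $E(\rho)$. Complete it to a basis with integer classes $u_1,u_2$. After applying a diagonal matrix and choosing the sign of $u_1$, we may write
$$
\rho=u_1+\alpha u_2+\beta\hat\gamma,\qquad \alpha\notin\Q.
$$
For every closed curve $\sigma\subset X$ disjoint from $\hat\gamma$, we then have
\begin{equation}\label{eq:two}
\rho(\sigma)=u_1(\sigma)+\alpha u_2(\sigma).
\end{equation}
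Also $\langle u_2,\rho\rangle=0$. We will show that the area measure is ergodic, contradicting Lemma~\ref{lm:drift}.

Let $N_k\to\infty$ be the denominators of the convergents of $\alpha$. For integers $(m,n)\neq(0,0)$ with $|n|<N_k$, we have
\begin{equation}\label{eq:dio}
|m+n\alpha|>\frac1{2N_k}.
\end{equation}
Put $Y_k=\mathrm{diag}(N_k^{-1},N_k)\cdot Y$.

\medskip\noindent\textbf{The sequence $(Y_k)$ has no thin cylinder.}
There is a constant $C$ such that $|u_2(\sigma)|\leq C\,\mathrm{length}(\sigma)$ for all closed curves $\sigma$ on $X$. Fix $\eps<\min(1/2,1/C)$ and $h>0$. Suppose that $Y_k$ has a cylinder of height at least $h$ and circumference at most $\eps$, and let $\sigma\subset X$ be a lift of its middle circle.

The length of $\gamma$ on $Y_k$ tends to zero. So $\sigma$ is disjoint from $\hat\gamma$ when $k$ is large. Measured on $X$, the length of $\sigma$ is at most $\eps N_k$, and $|\rho(\sigma)|\leq\eps/N_k$. By~\eqref{eq:two} and~\eqref{eq:dio}, $u_1(\sigma)=u_2(\sigma)=0$. Hence $\rho(\sigma)=0$ and the cylinder is horizontal, which we have excluded.

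By Proposition~\ref{prop:conn}, a subsequence converges to a connected surface $Y_\infty$ of area one.

\medskip\noindent\textbf{The area measure is ergodic.}
We follow the idea behind Masur's criterion~\cite{Ma}; see also~\cite{Mc3}. Let $f$ be a bounded measurable function on $Y$ that is constant along horizontal leaves. We also regard $f$ as a function on $X$ and on each $Y_k$.

The vertical flow $V_s$ on $X$ preserves area, and $\|f\circ V_s-f\|_{L^2}\to0$ as $s\to0$. A vertical displacement by $s$ on $Y_k$ is a displacement by $s/N_k$ on $Y$. So, on $Y_k$, the function $f$ is asymptotically invariant in $L^2$ under vertical displacements of bounded size.

Let $R$ be a closed rectangle in $Y_\infty$, with horizontal and vertical sides, that avoids the marked points. Let $R_k\subset Y_k$ be rectangles converging to $R$. On $R_k$, the function $f$ depends only on the vertical coordinate. Hence $\|f-m_k(R)\|_{L^2(R_k)}\to0$, where $m_k(R)$ is the mean of $f$ on $R_k$. If the interiors of $R$ and $R'$ meet, then $m_k(R)-m_k(R')\to0$.

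Since $Y_\infty$ is connected and has area one, the distance in $L^2(Y_k)$ from $f$ to the constants tends to zero. This distance does not depend on $k$. So $f$ is constant.
\end{proof}

\begin{Corollary}\label{cor:dich}
A completely algebraically periodic surface in $\QQQ(5,3)$ satisfies the topological Veech dichotomy, and so does its orientating double cover.
\end{Corollary}

\begin{proof}
A direction without saddle connections is minimal, both on $Y$ and on $X$. The direction of a saddle connection $\gamma$ is that of the absolute period of $\hat\gamma$, so Theorem~\ref{thm:per} applies to it.
\end{proof}

\section{Complete periodicity implies algebraic periodicity}\label{sec:conv}

Let $(X,\omega)$ be a translation surface with orbit closure $\MM$ of rank $r\geq2$. Assume that the image of the tangent space of $\MM$ in absolute cohomology is spanned by a rational subspace $V$. We use two known results.
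\begin{itemize}
\item Every closed $\GL^+(2,\R)$-invariant set is a finite union of affine invariant submanifolds~\cite{EMM}.
\item The space $V$ is symplectic, and the monodromy of $\MM$ on $V$ is Zariski dense in $\Sp(V)$~\cite{Fi,EFW}.
\end{itemize}

\subsection{Returns of a dense orbit}

Replace $\MM$ by a connected finite cover of its normalization that is a manifold. Let $\widetilde\MM$ be the universal cover, $\Pi$ the deck group, and $m:\Pi\to\Sp(V)$ the monodromy. The universal cover $\widetilde G$ of $\GL^+(2,\R)$ acts on $\widetilde\MM$ and commutes with $\Pi$. Let $O$ be the $\widetilde G$-orbit of a lift of $(X,\omega)$. The plane $P\subset V\otimes\R$ is constant along $O$. For an open set $U\subset\widetilde\MM$, put
$$
R(U)=\{m(\gamma):\gamma\in\Pi,\ \gamma U\cap O\neq\emptyset\}.
$$

\begin{Lemma}\label{lm:zar}
If $U$ is nonempty, then $R(U)$ is Zariski dense in $\Sp(V)$.
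\end{Lemma}

\begin{proof}
The set $R(U)$ is nonempty, because $\Pi O$ is dense. By Noetherianity, its Zariski closure is the same for all small enough neighborhoods $U$ of a point $y$. Call this closure $F(y)$. For $g\in\widetilde G$ and $\gamma\in\Pi$, we have
$$
F(gy)=F(y),\qquad F(\gamma y)=F(y)\,m(\gamma)^{-1}.
$$
Also $F(y')\subset F(y)$ for all $y'$ near $y$.

Let $\Omega$ be the open set on which $F$ is locally constant. In any open set, a point where $F$ is minimal for inclusion belongs to $\Omega$. So $\Omega$ is dense. Its complement descends to a closed, invariant, nowhere dense subset of $\MM$, which has real codimension at least two by~\cite{EMM}. Hence $\Omega$ is connected, and $F$ is constant on it. The constant value is a nonempty Zariski closed set that is invariant under right multiplication by $m(\Pi)$. It is therefore all of $\Sp(V)$. Every $U$ meets $\Omega$, and the lemma follows.
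\end{proof}

Let $\TT=E(\pi_P)\subset\mathrm{End}_\Q(V)$ be the envelope of the operator $\pi_P$. It consists of self-adjoint operators, and $E(\pi_Pc)=\TT c$ for every $c\in V$.

\begin{Lemma}\label{lm:scalar}
The space $\TT$ is not contained in $\R\,\Id+\R\,\pi_P$.
\end{Lemma}

\begin{proof}
The operator $\pi_P$ lies in $\TT\otimes\R$ and is not scalar. So if the lemma fails, $\TT$ contains an operator $T=a\,\Id+b\,\pi_P$ with $b\neq0$. Take $U$ relatively compact. For $g\in R(U)$, the operator $g^{-1}\pi_Pg$ is the projection attached to some point of $U$. Hence the operators $g^{-1}Tg$ are bounded. They also have bounded denominators, so there are finitely many of them. By Lemma~\ref{lm:zar} and the connectedness of $\Sp(V)$, the operator $T$ commutes with $\Sp(V)$. It is then scalar, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
Every translation surface has a cylinder, and cylinders persist under small deformations. So there is a nonempty open set $U$ on which a fixed curve is the core of a cylinder. Let $c\in V\setminus\{0\}$ be the symplectic projection of its class to $V$.

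For $g\in R(U)$, the class $\pi_Pgc$ is the transverse class of a cylinder direction of $(X,\omega)$. This direction is periodic, so
$$
\langle Sgc,Tgc\rangle=0\qquad\text{for all }S,T\in\TT.
$$
By Lemma~\ref{lm:zar}, this holds for all $g\in\Sp(V)$. Thus $\TT c'$ is isotropic for every $c'\in V$. Every absolute period of $\omega$ is the period of an element of $V$, so the surface is completely algebraically periodic.

We now have $\langle TSc',c'\rangle=0$ for all $c'$. This means that $TS$ is self-adjoint, so $TS=ST$. Hence every $T\in\TT$ commutes with $\pi_P$, and preserves $P$ and $P^\perp$. A self-adjoint operator on a symplectic plane is scalar. If $r=2$, we get $\TT\subset\R\,\Id+\R\,\pi_P$, contrary to Lemma~\ref{lm:scalar}.
\end{proof}

\begin{Corollary}\label{cor:rank}
In a stratum of quadratic differentials of dimension six, a completely periodic surface either has rank one, or is completely algebraically periodic and has a dense orbit in a component of a stratum of Table~\ref{tab}. In the strata of Table~\ref{tab}, the surfaces of rank one are the Veech surfaces.
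\end{Corollary}

\begin{proof}
The image of the tangent space of the orbit closure lies in $H\otimes\C$, and its distinct Galois conjugates are in direct sum~\cite{Wr1}. Since $\dim H\leq6$, this image is defined over $\Q$ when the rank is at least two. Theorem~\ref{thm:conv} then shows that a completely periodic surface is completely algebraically periodic and has rank three. So $\dim H=6$, and the orbit closure has the dimension of the stratum.

In the strata of Table~\ref{tab}, an orbit closure of rank one has dimension two. It is then a closed orbit, and closed orbits are those of Veech surfaces by a theorem of Smillie.
\end{proof}

\subsection{An obstruction}

Call a component of a stratum of Table~\ref{tab} \emph{split} if it contains a surface with a horizontal cylinder and two horizontal minimal components.

\begin{Proposition}\label{prop:split}
A surface with a dense orbit in a split component is not completely periodic. In a component that is not split, every completely algebraically periodic surface is completely periodic.
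\end{Proposition}

\begin{proof}
In a component that is not split, a cylinder direction has at most one minimal component. If its SAF-invariant vanishes, it has none, by Corollary~\ref{cor:lag}. This proves the second assertion.

Now take a surface with a horizontal cylinder $C$ and horizontal minimal components $A$ and $B$. By Lemma~\ref{lm:count}, $d(A)=d(B)=2$, and the classes of all edges of $\Gamma$ are proportional. The class $c$ of the core of $C$ is proportional to them as well. So the edges remain parallel to $C$ on a neighborhood $U$ of this surface, and the decomposition into $A$, $B$ and $C$ persists.

By Lemma~\ref{lm:types}, $W=H(A)$ is a symplectic plane, and $W\subset c^\perp$. Let $\pi_W$ be the symplectic projection onto it. Suppose that the direction of $C$ is periodic on some surface of $U$. Closed leaves in $A$ have pairwise orthogonal classes in $W$, and the other closed leaves are orthogonal to $W$. Hence the projection of the transverse class to $W$ has an isotropic envelope.

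Suppose that a completely periodic surface has a dense orbit in this component, and use the notation above with $V=H$. For $g\in R(U)$ and $S,T\in\TT$, we get
$$
\langle\pi_{gW}Sgc,\ \pi_{gW}Tgc\rangle=0.
$$
By Lemma~\ref{lm:zar}, this holds for all $g\in\Sp(H)$. So $\pi_{W'}\TT c'$ is isotropic for every $c'\in H\setminus\{0\}$ and every rational symplectic plane $W'\subset c'^\perp$.

The vectors $Sc'$ and $Tc'$ lie in $c'^\perp$, and they are orthogonal by Theorem~\ref{thm:conv}. Suppose that they are independent modulo $c'$. By Witt's theorem, $c'^\perp/c'$ has a symplectic basis $x_1,y_1,x_2,y_2$ in which they become $x_1+x_2$ and $y_1-y_2$. A lift $W'$ of the span of $x_1,y_1$ then gives a contradiction.

Thus $c'$, $Sc'$ and $Tc'$ are always linearly dependent. This is a polynomial identity, so it remains true over $\R$. Take $S=\pi_P$ and $c'=p+p'$, with nonzero $p\in P$ and $p'\in P^\perp$. Then $T(p+p')\in\R p+\R p'$ for all such $p$ and $p'$. It follows that $T$ is scalar on $P$ and on $P^\perp$, contrary to Lemma~\ref{lm:scalar}.
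\end{proof}

\section{Complete periodicity in dimension six}\label{sec:six}

We now decide which components are split. If a surface has a horizontal cylinder $C$ and horizontal minimal components $A,B$, then Lemma~\ref{lm:count} shows that there is no other component, and that
\begin{equation}\label{eq:nu}
d(A)=d(B)=2,\qquad \nu=2+\iota(A)+\iota(B).
\end{equation}

\begin{Proposition}\label{prop:unsplit}
The components $\QQQ(5,3)$, $\QQQ(3,-1^7)$ and $\QQQ^{\rm irr}(9,-1)$ are not split.
\end{Proposition}

\begin{proof}
For $\QQQ(5,3)$ this follows from Theorem~\ref{thm:one}.

The case of $\QQQ(3,-1^7)$ also follows from~\cite{Li}, but here is a direct argument. In genus zero, $A$ and $B$ have type $\QQQ(-1^4)$, so $\nu=2$. The two faces of $C$ lie on different components of $\Gamma$. One of these components does not contain the zero, so it is an edge joining two poles, and it borders only $C$. The remaining edge would have to border $A$, $B$ and $C$, which is impossible.

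By Chen and M\"oller~\cite{CM}, $\QQQ^{\rm irr}(9,-1)$ is the component on which there is a nonconstant meromorphic function whose only pole is the zero $z$ of $q$, with order at most three. Suppose that $Y$ lies in this component and decomposes into $A$, $B$ and $C$.

A component of type $\QQQ(-1^4)$ has at least three faces, because only the pole can be an isolated end. If one were present, there would be at least seven sides, whereas $\nu\leq3$ by~\eqref{eq:nu}. So $A$ and $B$ are slit tori, $\nu=4$, and $\Gamma$ has two vertices and four faces.

Replace $A$ and $B$ by slit planes, and $C$ by two half-infinite cylinders. This gives a meromorphic quadratic differential on a closed surface $S$ of Euler characteristic $2-4+4=2$. Each component of $S$ contains a vertex of $\Gamma$. These two vertices are the only singularities of odd order, so they lie in the same component. Thus $S$ is a sphere.

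Put $z$ at $\infty$, and the poles coming from $A$ and $B$ at $\pm1$. The differential is a multiple of
$$
\frac{dx^2}{(x-p)(x^2-1)^4N(x)^2},\qquad N(x)=(x-n_1)(x-n_2).
$$
Its square root has zero residue at $\pm1$, which means that
\begin{equation}\label{eq:res}
\frac1{2(1-p)}+1+\frac{N'(1)}{N(1)}=0,\qquad \frac1{2(1+p)}+1-\frac{N'(-1)}{N(-1)}=0.
\end{equation}

For $t\geq1$, let $Y_t$ be obtained from $Y$ by multiplying the lattices of both tori and the height of $C$ by $t$, keeping the slits unchanged. It lies in $\QQQ^{\rm irr}(9,-1)$. Every compact subset of $S\setminus\{\pm1,n_1,n_2\}$ embeds in $Y_t$ for large $t$.

Let $f_t$ be a function on $Y_t$ as in the criterion of Chen and M\"oller. Fix a small disc $D$ around $z$. Normalize $f_t$ so that it vanishes at a fixed point outside $D$, and so that $\max_{\partial D}|f_t|=1$. Then $|f_t|\leq1$ outside $D$. A subsequence converges to a nonconstant function $f$ that is bounded near the four punctures. So $f$ is a polynomial of degree at most three.

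If $f'(1)\neq0$, then for large $t$ the function $f_t$ maps a small circle around $1$ injectively. By the argument principle, it is injective on the one-holed torus bounded by this circle, which is impossible. So $f'(1)=0$, and likewise $f'(-1)=0$. We may therefore take $f=x^3-3x$.

The mean of $f_t$ is the same on all closed leaves of $C$, so $f(n_1)=f(n_2)$. Hence $N=x^2-sx+s^2-3$ for some $s$. This gives $N'(1)/N(1)=-1/(s+1)$ and $N'(-1)/N(-1)=-1/(s-1)$. The equations~\eqref{eq:res} become
$$
2(1-p)=-1-1/s,\qquad 2(1+p)=-1+1/s.
$$
Their sum is $4=-2$, a contradiction.
\end{proof}

\begin{Proposition}\label{prop:eleven}
The eleven components of the strata of Table~\ref{tab} that are not listed in Theorem~\ref{thm:C} are split.
\end{Proposition}

\begin{proof}
To \emph{insert a torus} along a horizontal path between singularities, cut along the path and glue in a torus that is slit along a horizontal segment of the same length. We always take the horizontal direction irrational on the torus. This creates a minimal component, and adds $2$ to the order at each end of the path.

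Let $C$ be a horizontal cylinder. We can close one of its boundary circles with any of the following caps. We list the singularities that each cap carries.
\begin{enumerate}
\item Fold the circle onto a segment: $(-1,-1)$.
\item Attach a generic quadrilateral along one side, and fold its other three sides at their midpoints: $(1,-1^3)$.
\item Take cap (1) and insert a torus along the segment: $(1,1)$.
\item Attach one bank of a slit torus, and fold the other bank: $(3,-1)$.
\end{enumerate}
Each of the caps (2), (3), (4) contains a minimal component. Using two of them gives split surfaces in
$$
\QQQ(1^2,-1^6),\ \QQQ(1^3,-1^3),\ \QQQ(3,1,-1^4),\ \QQQ(1^4),\ \QQQ(3,1^2,-1),\ \QQQ(3,3,-1^2).
$$
In the last case, take the two tori of different areas. The surface then has no involution exchanging its zeros, so it lies in the non-hyperelliptic component.

Next, use cap (1) on one side of $C$ and cap (2), (3) or (4) on the other. Insert a torus along the boundary circle on the second side, starting at a zero. This gives $\QQQ(5,-1^5)$, $\QQQ(5,1,-1^2)$ and $\QQQ(7,-1^3)$.

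Finally, take a slit torus, fold one bank, and attach the two boundary circles of $C$ to the two halves of the other bank. The result lies in $\QQQ(5,-1)$. Inserting a torus along the folded segment gives $\QQQ(7,1)$. Inserting it along a boundary circle of $C$ gives $\QQQ(9,-1)$. By Proposition~\ref{prop:unsplit}, this last surface is not in $\QQQ^{\rm irr}(9,-1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Surfaces of rank one are completely periodic by~\cite{Wr2}. By Propositions~\ref{prop:split} and~\ref{prop:unsplit}, so are the completely algebraically periodic surfaces in $\QQQ(5,3)$, $\QQQ^{\rm irr}(9,-1)$ and $\QQQ(3,-1^7)$. Surfaces in $\QQQ^{\rm hyp}(3,3,-1^2)$ are double covers of surfaces in $\QQQ(3,-1^7)$, and both properties are unaffected by branched covers.

The converse follows from Corollary~\ref{cor:rank} and Propositions~\ref{prop:split} and~\ref{prop:eleven}.
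\end{proof}

\section{Examples with dense orbits}\label{sec:ex}

\subsection{Proof of Theorem~\ref{thm:A}}

By Corollary~\ref{cor:dich}, complete algebraic periodicity implies the topological dichotomy, which implies complete periodicity. By Corollary~\ref{cor:rank}, a completely periodic surface either is Veech, or has a dense orbit and is completely algebraically periodic. Lemma~\ref{lm:cap} applies to all surfaces stabilized by a pseudo-Anosov homeomorphism, and in particular to Veech surfaces. This proves everything except the last assertion.

Fix a number field $K\subset\R$ of degree $d=2$ or $3$, and a generator $t$ of $K$. Identify $H$ symplectically with $K^2\oplus\Q^{6-2d}$, where $K^2$ carries the form $\mathrm{Tr}_{K/\Q}\det$. Let $T$ act by $t$ on the first summand and by $0$ on the second. It is self-adjoint, and its real eigenspace for the eigenvalue $t$ is a symplectic plane with field of definition $K$.

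The group $\Sp(H)$ of rational points is dense in $\Sp(H\otimes\R)$, which acts transitively on symplectic planes. So the corresponding eigenspaces of the rational conjugates of $T$ are dense among symplectic planes. By period coordinates and Lemma~\ref{lm:cap}, we get a dense set of completely algebraically periodic surfaces in $\QQQ(5,3)$. Each of them has a dense orbit or is a non-arithmetic Veech surface.

By~\cite[Theorem 1.5]{EFW}, all but finitely many non-arithmetic Teichm\"uller curves of a given genus lie in a finite union of orbit closures of rank two. The non-arithmetic Veech surfaces are therefore nowhere dense in $\QQQ(5,3)$. The remaining surfaces still form a dense set. \qed

\subsection{Proof of Theorem~\ref{thm:B}}

The angles of the triangle are $5\pi/18$, $6\pi/18$ and $7\pi/18$. Its unfolding $(X,\omega)$ is a cyclic cover of degree $18$ of the sphere, branched over three points. Let $R$ be the deck transformation with $R^*\omega=e^{i\pi/9}\omega$.

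The vertices of angles $50^\circ$ and $70^\circ$ each have one preimage, with cone angles $10\pi$ and $14\pi$. The vertex of angle $60^\circ$ has six regular preimages, each with a stabilizer of order three. So $\tau=R^9$ fixes only the two zeros, and $(X,\omega)$ is the orientating double cover of a surface in $\QQQ(5,3)$.

For a cyclic cover of the sphere branched over three points, each primitive character occurs once in $H^1(X,\C)$. So $P$ is an eigenspace of the self-adjoint operator $R^*+(R^*)^{-1}$. By Lemma~\ref{lm:cap} and Corollary~\ref{cor:dich}, the surface $(X,\omega)$ satisfies the topological dichotomy. Projecting to the triangle gives the statement about billiards.

By Theorem~\ref{thm:A}, it remains to see that $(X,\omega)$ is not a Veech surface. This triangle is not in Kenyon and Smillie's list of acute lattice triangles~\cite{KS}. We also give a direct verification.

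Let $e_j$, for $j\in\Z/18$, be the copies of the side opposite to the angle $60^\circ$. Orient them from the vertex of angle $50^\circ$, and normalize them to have holonomy $e^{ij\pi/9}$. They cut $X$ into six hexagons. The hexagon with index $j$ modulo $6$ has boundary
$$
e_j,\ -e_{j+11},\ e_{j+6},\ -e_{j+17},\ e_{j+12},\ -e_{j+5}.
$$
Put $x=2\cos(\pi/9)$, so that $x^3=3x+1$. Following the horizontal leaves through the hexagons gives the three cylinders below, together with their images under $\tau$.
$$
\begin{array}{l|c|c}
\text{edges crossed}&\text{circumference}&\text{height}/\sin(\pi/9)\\ \hline
e_5,\ e_{11},\ e_{16},\ e_4&x^2+x&x\\
e_5,\ e_6,\ e_1,\ e_8,\ e_3,\ e_4&x^2+2x&1\\
e_{12},\ e_6&x+1&x^2-2
\end{array}
$$
The ratio of the moduli of the first two is $x(x+2)/(x+1)=x^2-1$, which is irrational. Parallel cylinders on a Veech surface have commensurable moduli~\cite{Ve}. So $(X,\omega)$ is not a Veech surface, and its quotient has a dense orbit in $\QQQ(5,3)$. \qed

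\end{document}
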